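\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newcommand{\Ot}{\tilde{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\start}{\mathrm{start}}
\newcommand{\accept}{\mathrm{accept}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{claim}{Claim}
\newtheorem*{bphyp}{BP Hypothesis}
\newenvironment{reminder}[1]{\par\smallskip\noindent{\bf Reminder of #1 }\em}{\par\smallskip}

\title{Minimum Weight Cycles and Satisfiability:\\ Reductions and Nearly Tight Tradeoffs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how fast the girth of a directed graph with $n$ nodes and $m$ edges can be approximated. Chechik, Liu, Rotem and Sidford [STOC'20] achieve any constant ratio $\alpha\geq 2$ in $m^{1+O((\log\alpha)/\alpha)}$ time. The known hardness results stop below ratio $2$, and leave room for a $2$-approximation in linear time.

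We show that the known tradeoff is optimal up to the factor $\log\alpha$ in the exponent. Unless satisfiability of branching programs can be decided exponentially faster than by exhaustive search, every $\alpha$-approximation requires $m^{1+2/(3\alpha)-o(1)}$ time, and every ratio below $3$ requires $m^{4/3-o(1)}$ time. The bounds hold for unweighted graphs of bounded degree, and they also apply to algorithms that use fast matrix multiplication.

Our reduction works for growing ratios as well. A deterministic $\Ot(m)$-time algorithm with ratio $o(\log n/\log\log n)$ would prove that $\mathsf{NEXP}$ does not have polynomial-size formulas, whereas ratio $O(\log n)$ is achievable in this time.
\end{abstract}

\section{Introduction}

We study the problem of approximating the weight of a minimum cycle, the \emph{girth}, of a directed graph. In dense graphs the exact problem is closely tied to triangles. Itai and Rodeh~\cite{IR} solved the unweighted case in $\Ot(n^\omega)$ time, where $\omega$ is the matrix multiplication exponent. Roditty and Vassilevska Williams~\cite{RV} reduced the weighted case to minimum weight triangle and obtained $\Ot(Mn^\omega)$ time for integer weights of magnitude at most $M$. Very recently, Alman and Vassilevska Williams~\cite{AV} presented a truly subcubic algorithm for all pairs shortest paths (APSP), and hence for the girth. None of these algorithms is subquadratic when the graph is sparse. To go below quadratic time one turns to approximation.

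\paragraph{Approximating the girth.}
Pachocki et al.~\cite{PRSTV} gave an $O(k\log n)$-approximation in $\Ot(m^{1+1/k})$ time for directed graphs with nonnegative weights. Within the same time, Chechik, Liu, Rotem and Sidford~\cite{CLRS} achieved ratio $O(k\log\log n)$ deterministically and ratio $O(k\log k)$ with randomization. For small ratios, there is a $2$-approximation in $\Ot(m\sqrt n)$ time~\cite{DV,CL} and a $4$-approximation in $\Ot(mn^{1/3})$ time~\cite{HJVX}.

Much less is known about hardness. Lincoln, Vassilevska Williams and Williams~\cite{LVW} gave conditional lower bounds for the exact problem. Dalirrooyfard and Vassilevska Williams~\cite{DV} showed that a ratio below $2$ requires $m^{2-o(1)}$ time under the $k$-Cycle hypothesis, which is itself an assumption about finding directed cycles. For undirected graphs there are superlinear conditional bounds for ratios below $5/3$~\cite{ABKZ,KRV}. To our knowledge, no superlinear conditional lower bound has appeared for directed girth at any ratio $\alpha\geq2$. Is a tradeoff between time and accuracy necessary at all? We show that it is, under a weak assumption about satisfiability, and we determine it up to a logarithmic factor.

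\paragraph{Minimum cycle and satisfiability.}
The assumption has to be chosen with care. The APSP and 3SUM hypotheses are false~\cite{AV}. Recent preprints are reported to refute the Exponential Time Hypothesis (see~\cite[Section~6]{LP}), which would also refute its strong version for $k$-SAT. We use none of these. Following Abboud, Hansen, Vassilevska Williams and Williams~\cite{AHVW}, we reduce from the much more general problem of satisfiability of branching programs.

\begin{bphyp}
There is no $\delta>0$ for which a randomized algorithm decides the satisfiability of branching programs with $N$ variables and at most $2^{\delta N}$ nodes in $O(2^{(1-\delta)N})$ time.
\end{bphyp}

A refutation would give $O(2^{(1-\delta)N})$-time satisfiability algorithms, with a single $\delta>0$, for Boolean formulas of every polynomial size. The reported algorithms for $3$-SAT are not known to us to have such a consequence.

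\paragraph{Our results: reductions.}
For an integer $k\geq2$ let
\[
e_k=\lfloor 3(k-1)/2\rfloor,
\]
so that $e_2=1$, $e_3=3$, $e_4=4$ and $e_5=6$. Our main theorem is an unconditional reduction. It creates a gap of $k$ in a graph whose size is smaller than the number of assignments by a factor of about $2^s$.

\begin{theorem}\label{thm:main}
There is an absolute constant $c_0$ with the following property. Let $P$ be a branching program with $N$ variables and $S\geq N$ nodes, and let $k\geq2$ and $s\geq1$ be integers with $\log S\leq s\leq N/(e_k+1)$. In deterministic time
\[
2^{\,N-s+c_0\sqrt{s\log S}}
\]
one can construct an integer $L$ and an unweighted directed graph $G$, with in-degrees and out-degrees at most $2$, whose girth is $L$ if $P$ is satisfiable and at least $kL$ otherwise.
\end{theorem}

\paragraph{Our results: tradeoffs.}
Taking $k$ constant and $s$ as large as possible gives the following.

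\begin{theorem}\label{thm:constant}
Assume the BP Hypothesis. For every integer $k\geq2$, every $\alpha<k$ and every $\eps>0$, no randomized algorithm $\alpha$-approximates the girth in $O(n^{1+1/e_k-\eps})$ time, even in unweighted directed graphs with $m\leq 2n$.
\end{theorem}

Let $\tau(\alpha)$ be the infimum of all $\tau$ such that the girth of a directed graph with nonnegative weights can be $\alpha$-approximated in randomized $O((n+m)^\tau)$ time. Theorem~\ref{thm:constant} with $k=\lfloor\alpha\rfloor+1$, together with the algorithm of~\cite{CLRS}, nearly determines this function.

\begin{corollary}\label{cor:tradeoff}
Under the BP Hypothesis, for every $\alpha\geq2$,
\[
1+\frac{2}{3\alpha}\;\leq\;\tau(\alpha)\;\leq\;1+O\!\left(\frac{\log\alpha}{\alpha}\right).
\]
\end{corollary}

Table~\ref{tab:bounds} shows the first few cases. Its first row recovers the bound of~\cite{DV} from the BP Hypothesis in place of the $k$-Cycle hypothesis.

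\begin{table}[ht]
\centering
\begin{tabular}{c|c|c|c}
ratio & earlier lower bound & Theorem~\ref{thm:constant} & upper bound\\ \hline
$1\leq\alpha<2$ & $2$~\cite{DV} & $2$ & $2$\\
$2\leq\alpha<3$ & none & $4/3$ & $3/2$~\cite{DV,CL}\\
$3\leq\alpha<4$ & none & $5/4$ & $3/2$~\cite{CLRS}\\
$4\leq\alpha<5$ & none & $7/6$ & $4/3$~\cite{HJVX}\\
large $\alpha$ & none & $1+2/(3\alpha)$ & $1+O((\log\alpha)/\alpha)$~\cite{CLRS}
\end{tabular}
\caption{Bounds on the exponent $\tau(\alpha)$. All lower bounds are conditional.}\label{tab:bounds}
\end{table}

\paragraph{Our results: near-linear time.}
With $k=\lceil\log n/\log\log n\rceil$, the deterministic algorithm of~\cite{CLRS} gives an $O(\log n)$-approximation in $\Ot(m)$ time. Improving this ratio by a factor of $\omega(\log\log n)$ would settle a central question in circuit complexity.

\begin{theorem}\label{thm:linear}
Suppose that a deterministic $\Ot(n+m)$-time algorithm approximates the girth of unweighted directed graphs within $o(\log n/\log\log n)$. Then for every constant $c$, the satisfiability of branching programs with $N$ variables and $N^c$ nodes can be decided in deterministic $O(2^N/N^c)$ time. Consequently, $\mathsf{NEXP}$ does not have polynomial-size Boolean formulas.
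\end{theorem}

\section{Preliminaries}

Logarithms are in base $2$, and $\Ot$ hides polylogarithmic factors. We write $n$ and $m$ for the numbers of nodes and edges of a graph and $g$ for its girth, with $g=\infty$ if the graph is acyclic. An \emph{$\alpha$-approximation} is a value $\hat g$ with $g\leq\hat g\leq\alpha g$. Randomized algorithms may err with probability $1/3$. A directed graph is \emph{layered} if its nodes are split into layers $0,\ldots,T$ and every edge goes from one layer to the next.

A \emph{branching program} is a directed acyclic graph with two distinguished nodes, $\start$ and $\accept$, where $\accept$ is a sink. Every node other than $\accept$ is labeled by a Boolean variable, and every edge is labeled $0$ or $1$. An edge is \emph{consistent} with an assignment if its label equals the value of the variable at its tail. The program \emph{accepts} the assignment if there is a path of consistent edges from $\start$ to $\accept$, and it is \emph{satisfiable} if it accepts some assignment. A node may have several outgoing edges with the same label, so programs may be nondeterministic. We can always ensure $S\geq N$ by adding isolated nodes. A formula over $\wedge,\vee,\neg$ can be converted in polynomial time into a branching program whose size is linear in that of the formula.

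A \emph{parity program} is defined in the same way, except that a node is labeled by an affine function over $\F_2$ of the input bits. Substituting affine functions for the variables of a branching program gives a parity program with the same nodes.

For $q=2^s$ we identify the field $\F_q$ with $\{0,1\}^s$ through a basis over $\F_2$. The field can be constructed by exhaustive search in $2^s s^{O(1)}$ time. Multiplication by a fixed field element is then a linear map on $\F_2^s$.

\section{Our approach}\label{s-approach}

Suppose first that $P$ has two $s$-bit inputs $a$ and $b$. We want to examine all $2^{2s}$ assignments with a graph of size about $2^s$. A node of such a graph can remember only about $s$ bits. It can store $a$, but then $b$ must be guessed, a small block at a time, whenever the program reads it. We need to force all of these guesses to agree.

We keep a register that starts at $a$, and we regard $a$ and $b$ as integer vectors. In each step we guess $b$ and add it to the register. After $t$ steps with the same guess the register holds $a+tb$, so guessing a block of $b$ also reveals the corresponding block of $a$. After $S$ steps we guess $b$ once more and subtract $Sb$. A small counter does the same with the squared norms of the guesses. The following lemma shows that the register and the counter both return to their initial values only if all guesses were equal.

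\begin{lemma}[Equal guesses]\label{lem:convex}
Let $b^0,\ldots,b^S$ be real vectors such that $\sum_{t<S}b^t=Sb^S$ and $\sum_{t<S}\|b^t\|^2=S\|b^S\|^2$. Then $b^0=\cdots=b^S$.
\end{lemma}
\begin{proof}
We have $\sum_{t<S}\|b^t-b^S\|^2=\sum_{t<S}\|b^t\|^2-2\langle Sb^S,b^S\rangle+S\|b^S\|^2=0$.
\end{proof}

This is Behrend's convexity argument~\cite{Behrend}. Alon~\cite{Alon} used it to build layered graphs whose only short cycles are of the form $a,a+b,a+2b,\ldots$, and Abboud, Lewi and Williams~\cite{ALW} used it to enforce consistency in reductions. Computing in a register that is already full, and restoring it afterwards, is the idea of catalytic computation~\cite{BCKLS}.

In Section~\ref{s-gadget} we turn this into a gadget with an entry and an exit for each $a$. The gadget leads from $a$ back to $a$ exactly when $a$ extends to a satisfying assignment. Gluing the exits to the entries gives a gap of $2$. It guarantees no more, because we have no control over the paths that change $a$. One traversal may lead from $a$ to $a'$, and a second one may undo the change.

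To get a larger gap we make such changes hard to undo. We identify the partial assignments with the \emph{edges} of a bipartite graph $H$ of degree $2^s$ and girth at least $2k$. Every node of $H$ gets its own gadget, whose register selects one of the edges at that node. A cycle must alternate between gadgets of left nodes and gadgets of right nodes. There are now two cases.
\begin{itemize}
\item A satisfying assignment lets us stay on a single edge of $H$, and closes a cycle after two gadgets.
\item If there is no satisfying assignment, every gadget moves us to a \emph{different} edge. We then walk in $H$ without backtracking, and need at least $2k$ gadgets to return.
\end{itemize}

One difficulty remains. The gadgets at the two ends of an edge must read the same assignment from it, although each sees its register only one block at a time. In Section~\ref{s-gap} we resolve this with the graphs of Lazebnik, Ustimenko and Woldar~\cite{LU,LUW}. In these graphs the name of an edge is an affine function of its index at either endpoint, and an affine function can be evaluated block by block.

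\section{Simulating a program by a sparse graph}\label{s-gadget}

In this section we construct the gadget. Throughout, $\rho=\sqrt{s\log S}$. When $1\leq\log S\leq s$ we have $\log S\leq\rho\leq s$ and $\sqrt s\leq\rho$. In particular, every polynomial in $s$ and $S$ is $2^{O(\rho)}$.

\begin{lemma}\label{lem:gadget}
Let $P$ be a parity program with $S\geq2$ nodes and inputs $a,b\in\{0,1\}^s$, where $\log S\leq s$. In $2^{s+O(\rho)}$ time one can construct a layered graph $\Gamma(P)$ with layers $0,\ldots,T$, where $T\geq3$ depends only on $s$ and $S$, such that:
\begin{enumerate}
\item layer $0$ consists of nodes $\inn(a)$, and layer $T$ of nodes $\out(a)$, one for each $a\in\{0,1\}^s$;
\item there is a path from $\inn(a)$ to $\out(a)$ if and only if $P$ accepts $(a,b)$ for some $b$.
\end{enumerate}
\end{lemma}

The lemma makes no claim about paths from $\inn(a)$ to $\out(a')$ with $a'\neq a$.

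\begin{proof}
Label $\accept$ by the constant function $0$ and give it a loop labeled $0$. Then $P$ accepts an input exactly when there is a walk of $S$ consistent edges from $\start$ to $\accept$.

Let $h=\lceil\rho\rceil$ and $J=\lceil s/h\rceil$. Split the $s$ bit positions into $J$ blocks of at most $h$ bits each, and read block $i$ as an integer in $B_i=\{0,\ldots,Q_i-1\}$. Thus $Q_i\leq2^h$ and $\prod_iQ_i=2^s$, and we view $a$ and $b$ as vectors in $B_1\times\cdots\times B_J$. Since the label $f_u$ of a program node $u$ is affine, we can write it as
\[
f_u(a,b)=f_{u,1}(a_1,b_1)\oplus\cdots\oplus f_{u,J}(a_J,b_J).
\]

\smallskip\noindent\emph{Nodes.}
A \emph{state} is a tuple $(x,y,u,\pi)$. The register $x$ is an integer vector with $0\leq x_i\leq(S+1)(Q_i-1)$ for $1\leq i\leq J$. The counter $y$ is an integer with $0\leq y\leq SJ4^h$. Finally, $u$ is a node of $P$ and $\pi$ is a bit. Let $T=(S+1)J$. Each of the layers $1,\ldots,T-1$ has a node for every state. Layers $0$ and $T$ contain only the states
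\[
\inn(a)=(a,0,\start,0)\qquad\text{and}\qquad\out(a)=(a,0,\accept,0),
\]
respectively.

\smallskip\noindent\emph{Edges.}
For $0\leq t\leq S$ and $1\leq i\leq J$, the edges from layer $tJ+i-1$ to layer $tJ+i$ process block $i$ in \emph{pass} $t$. From the state $(x,y,u,\pi)$, guess any $\beta\in B_i$ such that $x_i-t\beta\in B_i$, and update the state as follows.
\begin{itemize}
\item If $t<S$, perform, in this order,
\[
\pi\gets\pi\oplus f_{u,i}(x_i-t\beta,\beta),\qquad x_i\gets x_i+\beta,\qquad y\gets y+\beta^2.
\]
If moreover $i=J$, choose any edge of $P$ that leaves $u$ and has label $\pi$, replace $u$ by its head, and reset $\pi$ to $0$. If there is no such edge, discard the guess.
\item If $t=S$, perform $x_i\gets x_i-S\beta$ and $y\gets y-S\beta^2$.
\end{itemize}
We add an edge to every resulting state that belongs to the next layer.

\smallskip\noindent\emph{Correctness.}
Consider a sequence of moves from $\inn(a)$ that guesses the same vector $b$ in every pass. When block $i$ is processed in pass $t$ we have $x_i=a_i+tb_i$, so the guess is allowed and $x_i-t\beta=a_i$. Hence every pass $t<S$ computes $\pi=f_u(a,b)$, and the program edges that it may follow are exactly those that leave $u$ and are consistent with $(a,b)$. The register and the counter stay within their ranges, and pass $S$ restores them to $a$ and $0$. Such a sequence can therefore end in $\out(a)$ if and only if $P$ accepts $(a,b)$.

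Now take any path from $\inn(a)$ to $\out(a)$, and let $b^t$ be the vector of its guesses in pass $t$. The final values of the register and the counter give
\[
a+\sum_{t<S}b^t-Sb^S=a\qquad\text{and}\qquad\sum_{t<S}\|b^t\|^2-S\|b^S\|^2=0.
\]
By Lemma~\ref{lem:convex} all the $b^t$ are equal, so the path is of the kind just considered. This proves the second property.

\smallskip\noindent\emph{Size.}
A layer has at most $2^s\cdot(S+1)^J\cdot(SJ4^h+1)\cdot2S$ nodes, and a node has at most $2^hS$ outgoing edges. We have $h\leq2\rho$ and
\[
J\leq J\log(S+1)\leq(s/\rho+1)\cdot2\log S\leq4\rho.
\]
Thus the number of layers, the out-degree, and every factor above other than $2^s$ are $2^{O(\rho)}$. Each edge can be generated in time polynomial in $s$ and $S$.
\end{proof}

\section{Girth $L$ versus girth $kL$}\label{s-gap}

In this section we combine the gadgets to prove Theorem~\ref{thm:main}, and then derive Theorems~\ref{thm:constant} and~\ref{thm:linear}.

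\paragraph{Graphs of large girth with affine edge names.}
Let $q=2^s$ and $d\geq2$. The bipartite graph $D(d,q)$ of Lazebnik and Ustimenko~\cite{LU} has a copy of $\F_q^d$ on each side. Numbering the coordinates consecutively, a left node $p$ and a right node $l$ are adjacent if for every $2\leq i\leq d$,
\begin{equation}\label{eq:D}
p_i+l_i=\begin{cases}
p_1l_{i-1}&\text{if } i\in\{2,3\},\\
p_{i-2}l_1&\text{if } i\geq4\text{ and } i\equiv0,1\pmod4,\\
p_1l_{i-2}&\text{if } i\geq4\text{ and } i\equiv2,3\pmod4.
\end{cases}
\end{equation}
These equations can be solved in order of $i$. Hence every node has exactly one neighbor with any given first coordinate, and the graph is $q$-regular. We use two known facts, which are Proposition~2.1(iii) of~\cite{LUW} and the invariants given in the proof of Lemma~3.1 there.

\begin{theorem}[Lazebnik, Ustimenko and Woldar~\cite{LU,LUW}]\label{thm:luw}
The girth of $D(2,q)$ is at least $6$, and for odd $d\geq3$ the girth of $D(d,q)$ is at least $d+5$. Moreover, for each $2\leq r\leq\lfloor(d+2)/4\rfloor$ there is an explicit quadratic polynomial of the form
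\[
I_r(p)=p_{4r-2}+\phi_r(p_1,\ldots,p_{4r-3})
\]
that is constant on the left nodes of each connected component of $D(d,q)$.
\end{theorem}

\begin{lemma}\label{lem:lines}
Let $k\geq3$, $e=e_k$ and $q=2^s$. There is a $q$-regular bipartite graph $H$ of girth at least $2k$ whose edges are named bijectively by the vectors of $\F_q^e$, such that the edges at each node $v$ form a line $\{c_v+zc'_v: z\in\F_q\}$. The pairs $(c_v,c'_v)$ of all left nodes and of all right nodes can be listed in $q^e(ks)^{O(1)}$ time.
\end{lemma}

\begin{proof}
Let $d=2$ if $k=3$, and $d=2k-5$ otherwise. Let $t=\lfloor(d+2)/4\rfloor$. Let $H$ be the union of those components of $D(d,q)$ on which $I_r=0$ for all $2\leq r\leq t$. By Theorem~\ref{thm:luw}, $H$ is $q$-regular and has girth at least $2k$.

For a left node $p$, let $\bar p$ be $p$ with the coordinates $4r-2$, $2\leq r\leq t$, deleted. The equation $I_r(p)=0$ determines $p_{4r-2}$ from the earlier coordinates. Hence $p\mapsto\bar p$ is a bijection from the left nodes of $H$ to $\F_q^{d-t+1}$. Give the edge $\{p,l\}$ the name $(\bar p,l_1)$. This is a bijection from the edges of $H$ to $\F_q^{d-t+2}$. For $k=3$ we have $d-t+2=3=e_3$, and for $k\geq4$,
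\[
d-t+2=2k-3-\lfloor(2k-3)/4\rfloor=\lceil(6k-9)/4\rceil=e_k.
\]

The edges at a left node $p$ have the names $(\bar p,z)$, $z\in\F_q$, which form a line. Now fix a right node $l$, and consider its neighbor $p$ with $p_1=z$. For fixed $l$, the right-hand side of the $i$th equation in~\eqref{eq:D} is a constant multiple of an earlier coordinate of $p$. By induction, each $p_i$ is an affine function of $z$. So the name $(\bar p,l_1)$ is an affine function of $z$ whose first coordinate is $z$, and these names also form a line.

To list the lines, go over all $q^e$ names and recover the two endpoints of each edge from the $I_r$ and~\eqref{eq:D}. Each left node has exactly one edge with $l_1=0$, and each right node has exactly one edge with $p_1=0$. When we meet this edge, we compute the line of the node from its points $z=0$ and $z=1$.
\end{proof}

\paragraph{The reduction.}
We are ready to prove the main theorem.

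\begin{reminder}{Theorem~\ref{thm:main}}
Let $P$ be a branching program with $N$ variables and $S\geq N$ nodes, and let $k\geq2$ and $s\geq1$ satisfy $\log S\leq s\leq N/(e_k+1)$. In deterministic time $2^{N-s+c_0\sqrt{s\log S}}$ one can construct an integer $L$ and an unweighted directed graph $G$, with in-degrees and out-degrees at most $2$, whose girth is $L$ if $P$ is satisfiable and at least $kL$ otherwise.
\end{reminder}

Let $e=e_k$, $q=2^s$ and $N_0=N-(e+1)s\geq0$. Write an assignment as
\[
(w,x,b)\in\{0,1\}^{N_0}\times\F_q^e\times\{0,1\}^s.
\]
We first ignore the degrees. We build a graph $G_w$ for every $w$, and let $G'$ be the disjoint union of these graphs.

If $k=2$, then $e=1$. Let $G_w$ be the gadget of Lemma~\ref{lem:gadget} for the program $P(w,\cdot,\cdot)$, with $\out(x)$ identified with $\inn(x)$ for every $x$. Every cycle length is a multiple of $T$, and a cycle of length $T$ is a path from $\inn(x)$ to $\out(x)$ for some $x$. Thus $G'$ has girth $T$ if $P$ is satisfiable, and girth at least $2T$ otherwise.

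Now let $k\geq3$ and take $H$ from Lemma~\ref{lem:lines}. We identify each edge of $H$ with its name. For a node $v$ of $H$ define
\[
P_{w,v}(z,b)=P(w,\;c_v+zc'_v,\;b),\qquad z\in\F_q,\quad b\in\{0,1\}^s.
\]
Every bit of $c_v+zc'_v$ is an affine function of the bits of $z$, so $P_{w,v}$ is a parity program with $S$ nodes.

The graph $G_w$ has two \emph{terminals}, $x^0$ and $x^1$, for every edge $x$ of $H$. It also has a copy of $\Gamma(P_{w,v})$ for every node $v$ of $H$, which we call the gadget of $v$. For each $z\in\F_q$, with $x=c_v+zc'_v$, we make the following identifications:
\begin{itemize}
\item if $v$ is a left node, then $\inn(z)=x^0$ and $\out(z)=x^1$;
\item if $v$ is a right node, then $\inn(z)=x^1$ and $\out(z)=x^0$.
\end{itemize}
The gadgets are layered and share only terminals. Therefore every cycle of $G_w$ consists of an even number of paths of length $T$, which pass alternately through gadgets of left nodes and of right nodes. In particular, every cycle length is a multiple of $2T$.

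\begin{claim}\label{clm:yes}
If $P$ is satisfiable, then $G'$ has girth $2T$.
\end{claim}
\begin{proof}
Suppose that $P$ accepts $(w,x,b)$. Let $v$ be either endpoint of the edge $x$, and write $x=c_v+zc'_v$. Then $P_{w,v}$ accepts $(z,b)$, so the gadget of $v$ has a path from $\inn(z)$ to $\out(z)$. The left endpoint gives a path from $x^0$ to $x^1$, and the right endpoint gives a path from $x^1$ to $x^0$. Together they form a cycle of length $2T$.
\end{proof}

\begin{claim}\label{clm:no}
If $P$ is unsatisfiable, then $G'$ has girth at least $2kT$.
\end{claim}
\begin{proof}
Consider a cycle of length $2jT$ in some $G_w$. Let it pass through the gadgets of $v_1,\ldots,v_{2j}$ in this order, with indices taken modulo $2j$. It leaves the gadget of $v_i$ and enters the gadget of $v_{i+1}$ at a terminal of some edge $x_i$ of $H$. This edge is incident to both $v_i$ and $v_{i+1}$. As they lie on opposite sides, $x_i=\{v_i,v_{i+1}\}$.

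Suppose that $x_{i-1}=x_i$ for some $i$. Then the cycle contains a path from $\inn(z)$ to $\out(z)$ in the gadget of $v_i$, for some $z$. By Lemma~\ref{lem:gadget} the program $P_{w,v_i}$ is satisfiable, and hence so is $P$, a contradiction.

Thus every $v_i$ is incident to two distinct edges $x_{i-1}$ and $x_i$. The edges $x_1,\ldots,x_{2j}$ therefore form a subgraph of $H$ with minimum degree at least $2$. This subgraph contains a cycle, whose length is at most $2j$. Since $H$ has girth at least $2k$, we get $j\geq k$.
\end{proof}

The graph $H$ has $2q^{e-1}$ nodes. So for every $k\geq2$ we build at most $2^{N_0}\cdot2q^{e-1}=2^{N-2s+1}$ gadgets, each in $2^{s+O(\rho)}$ time. Since $q^e\leq2^{N-s}$ and $k\leq N\leq S$, the field and the graph $H$ can be constructed within the same total time, $2^{N-s+O(\rho)}$.

\paragraph{Degree reduction.}
Choose an integer $\Delta=O(N)$ such that all degrees in $G'$ are at most $2^\Delta$. Attach to each node a binary out-tree with one leaf for each outgoing edge, and a binary in-tree with one leaf for each incoming edge. Place all leaves at depth exactly $\Delta$, allowing tree nodes with a single child. Then replace every edge of $G'$ by an edge between its two leaves.

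In the resulting graph $G$ all in-degrees and out-degrees are at most $2$. Every edge of $G'$ has become a path of length $2\Delta+1$, and the cycles of $G$ correspond exactly to those of $G'$. The size grows by a factor of $O(N)=2^{O(\rho)}$. Setting $L=(2\Delta+1)T$ for $k=2$, and $L=2(2\Delta+1)T$ for $k\geq3$, completes the proof of Theorem~\ref{thm:main}.

\paragraph{Constant ratios.}
An approximation $\hat g$ of the girth of $G$ with ratio less than $k$ satisfies $\hat g<kL$ exactly when $P$ is satisfiable. It remains to choose the parameters.

\begin{proof}[Proof of Theorem~\ref{thm:constant}]
Let $e=e_k$, and suppose that there is an $\alpha$-approximation in $O(n^\gamma)$ time, where $\gamma=1+1/e-\eps$. By decreasing $\eps$ we may assume that $1\leq\gamma\leq2$. Choose $0<\delta<1/(e+1)$ so small that $\delta+2c_0\sqrt\delta\leq\eps/2$.

Let $P$ have $N$ variables and $S$ nodes, where $N$ is large and $N\leq S\leq2^{\delta N}$. Apply Theorem~\ref{thm:main} with $s=\lfloor N/(e+1)\rfloor\geq\log S$. The construction time, and hence the size of $G$, is $O(2^{\mu N})$ with $\mu=e/(e+1)+c_0\sqrt\delta$. We can therefore decide whether $P$ is satisfiable in $O(2^{\gamma\mu N})$ time. Since
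\[
\gamma\mu\leq1-\frac{\eps e}{e+1}+2c_0\sqrt\delta\leq1-\frac\eps2+2c_0\sqrt\delta\leq1-\delta,
\]
this contradicts the BP Hypothesis.
\end{proof}

\paragraph{Growing ratios.}
For Theorem~\ref{thm:linear} we need the following result, which is Theorem~1.3 of~\cite{Williams} for the class $\mathsf{NC}^1$ of polynomial-size formulas. Its use as a barrier for polynomial-time problems follows~\cite{AHVW}.

\begin{theorem}[Williams~\cite{Williams}]\label{thm:williams}
Suppose that for every constant $c$, the satisfiability of Boolean formulas with $N$ variables and size $N^c$ can be decided in deterministic $O(2^N/N^c)$ time. Then $\mathsf{NTIME}[2^n]$ does not have nonuniform polynomial-size formulas.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Suppose that the algorithm has ratio $\alpha(n)=o(\log n/\log\log n)$, and takes $O(n\log^{c_1}n)$ time when $m\leq2n$. Fix an integer $c\geq1$, and let $P$ have $N$ variables and $S=N^c$ nodes. Choose an integer constant $\lambda\geq1$ with $\lambda^2-c_0\lambda\geq c+c_1$, and put
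\[
\sigma=\lceil\log S\rceil,\qquad s=\lambda^2\sigma,\qquad k=\lfloor2N/(3s)\rfloor.
\]
For large $N$ we have $k\geq2$ and $e_k+1\leq3k/2\leq N/s$, so Theorem~\ref{thm:main} applies. The construction time and the number $n$ of nodes are at most
\[
2^{N-(\lambda^2-c_0\lambda)\sigma}\leq2^N/N^{c+c_1}.
\]
As $n\leq2^N$, the ratio $\alpha(n)$ is $o(N/\log N)$, whereas $k=\Theta(N/\log N)$. Hence for large $N$ the algorithm decides whether $P$ is satisfiable, and it takes $O(nN^{c_1})=O(2^N/N^c)$ time. Formulas convert to branching programs of linear size, so Theorem~\ref{thm:williams} gives the last assertion.
\end{proof}

\section{Discussion}

Corollary~\ref{cor:tradeoff} leaves a factor of $\log\alpha$ between the two bounds on $\tau(\alpha)-1$, and we do not know how to remove it. A better choice of $H$ could improve only the constant $2/3$, because a $q$-regular graph of girth at least $2k$ has at least $(q-1)^k$ edges. An $O(k)$-approximation in $\Ot(m^{1+1/k})$ time would close the gap. For ratio $2$ the exponent remains between $4/3$ and $3/2$.

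Our reduction does not apply to undirected graphs with nonnegative weights, since the gadgets can have short cycles once the directions are dropped. It does extend to two other settings.

\paragraph{Extension to undirected graphs with negative weights.}
Roditty and Vassilevska Williams~\cite{RV} pointed out that their methods do not cover undirected graphs that have negative edges but no negative cycles. Cygan, Gabow and Sankowski~\cite{CGS} later solved this case in $\Ot(Mn^\omega)$ time. In sparse graphs it is hard even to approximate.

\begin{corollary}
Theorem~\ref{thm:constant} also holds for undirected graphs with $O(n)$ edges and integer weights in which every simple cycle has positive weight.
\end{corollary}
\begin{proof}
Take $G$ and $L$ from Theorem~\ref{thm:main}, and let $W=kL$. Replace each node $v$ by an undirected edge $\{v^-,v^+\}$ of weight $-W$, and each edge $(u,v)$ by an undirected edge $\{u^+,v^-\}$ of weight $W+1$. Consider a simple cycle with $i$ positive edges and $j$ negative edges. The negative edges form a matching, so $j\leq i$, and the cycle has weight $i+(i-j)W>0$. If $j<i$, this weight exceeds $kL$. The cycles with $j=i$ alternate between the two kinds of edges, and they correspond exactly to the directed cycles of length $i$ in $G$. So the minimum cycle weight is $L$ if $P$ is satisfiable and at least $kL$ otherwise, and the proof of Theorem~\ref{thm:constant} applies.
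\end{proof}

\paragraph{Extension to roundtrip distances.}
The \emph{roundtrip distance} between $u$ and $v$ is the distance from $u$ to $v$ plus the distance from $v$ to $u$. Chechik and Lifshitz~\cite{CL26} give an oracle that approximates it within a factor of $3$, with $\Ot(m\sqrt n)$ expected preprocessing time and $O(\log n)$ query time. No constant factor allows both near-linear preprocessing and polylogarithmic queries.

\begin{corollary}
Assume the BP Hypothesis, and let $k\geq2$, $\alpha<k$ and $0<\eps\leq1/e_k$. No oracle $\alpha$-approximates roundtrip distances in directed graphs with $m\leq2n$ with preprocessing time $O(n^{1+1/e_k-\eps})$ and query time $O(n^{1/e_k-\eps})$.
\end{corollary}
\begin{proof}
The girth is the minimum roundtrip distance between the two ends of an edge. Hence $m$ queries give an $\alpha$-approximation of the girth. If the oracle is randomized, we answer each query by the median of $O(\log n)$ independent copies. This contradicts Theorem~\ref{thm:constant}.
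\end{proof}

\end{document}
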